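# Feedback Stabilization of Steady Euler and Ideal MHD Flows via Localized In-Domain Actuation

Claude

*Autonomous unpublished manuscript*

**Abstract**—We characterize the smooth steady solutions of the three-dimensional incompressible Euler equations that can be locally exponentially stabilized by a force confined to a given subregion of a bounded domain. Stabilization is possible if and only if every streamline meets that subregion. In this case a linear, static feedback law achieves any prescribed decay rate for the nonlinear system, however unstable the flow is. The design also applies to ideal magnetohydrodynamic (MHD) flows whose two Alfvén families are swept in a common direction, and the same characterization holds for field-aligned, super-Alfvénic flows. The feedback turns the linearized system into a cascade, in which an autonomous stable subsystem drives a transport subsystem. The proofs combine an exponentially weighted functional, a unique continuation argument, and a wave-packet construction.

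## I. Introduction

Steady flows of ideal fluids and plasmas are often unstable, and actuators usually reach only part of the region that they occupy. Without viscosity, an instability may occur at arbitrarily short wavelengths and along a single streamline [1], [2], so that infinitely many modes have to be controlled at once. The purpose of this paper is to determine where actuators must be placed in order to hold such a flow, and to construct a feedback law that holds it.

For viscous fluids the theory is well developed. Steady solutions of the Navier–Stokes equations and of the viscous, resistive MHD equations can be stabilized by localized feedback [3], [4], [5], [6], with recent quantitative results in [7]. These designs rely on parabolic smoothing, which leaves only finitely many unstable modes.

Much less is known for ideal flows. The feedback laws of Coron [8] and Glass [9] stabilize a planar fluid at rest. Nersisyan [10] steers a planar fluid asymptotically to a uniform flow in a strip, and Morgulis and Yudovich [11] study stability due to wash-out through permeable walls. Exact controllability is known for the Euler equations [12], [13] and in several settings for ideal MHD [14], [15], [16]. Those controls are open-loop and drive the fluid far from its target. Lyapunov designs for multi-dimensional hyperbolic systems [17], [18] do not cover the nonlocal pressure. To our knowledge, feedback stabilization of a general rotational steady Euler flow, or of a steady ideal MHD flow, has remained open.

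A related design is the traffic controller of Bekiaris-Liberis and Delis [19]. They use an in-domain input to break the loop between two characteristic variables. One variable becomes autonomous and stable. The other keeps a destabilizing source term, which is dominated by transport in an exponentially weighted norm. Like them, we use an in-domain input and a weighted norm, here for the Elsässer variables of an ideal flow, and our linearized closed loop is also a cascade. Since our actuator is localized, we cannot cancel the coupling pointwise. We show instead that the weight dominates vortex stretching and pressure up to a finite-dimensional remainder. We then prove that this remainder is controllable, and we make it the autonomous part of the cascade.

Several tools come from elsewhere. Exponential weights along a flow appear already in [8]. Modal decomposition combined with unique continuation is the method of [4], [5]. Closing a quasilinear estimate through high-frequency damping is done, for example, in [20]. The wave packets are those of [1], [2], and the geometric condition is an analogue of the one for waves in [21].

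Section II presents the model and Section III the control design. Section IV states the stability results, Section V gives an example, and Section VI concludes. Proofs are in the appendices.

*Notation:* The domain $\Omega\subset\mathbb R^3$ is bounded, connected, and smooth, with outward normal $n$. We write $\|\cdot\|_s$ for the $H^s(\Omega)$ norm and $\langle\cdot,\cdot\rangle$ for the bilinear $L^2$ pairing. For integers $s\ge0$ we set
$$X^s=\{v\in H^s:\operatorname{div}v=0,\ v\cdot n=0\},\qquad \mathcal X^s=X^s\times X^s .$$
The $L^2$ projection onto $X^0$ is $P$, and $Q=I-P$. The vector $(\nabla Z)^Tv$ has components $\sum_j\partial_iZ_j\,v_j$, and $\nabla^s$ collects all derivatives of order $s$.

## II. Ideal Flow Model with Localized Actuation

### A. Description of the model

We consider the system
$$u_t+u\cdot\nabla u-b\cdot\nabla b+\nabla p=h+f,\tag{1}$$
$$b_t=\operatorname{curl}(u\times b+E),\tag{2}$$
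$$\operatorname{div}u=\operatorname{div}b=0\ \text{ in }\Omega,\qquad u\cdot n=b\cdot n=0,\quad n\times E=0\ \text{ on }\partial\Omega.\tag{3}$$
Here $u$ is velocity, $b$ is magnetic field, $p$ is total pressure, and $h$ is a given smooth, steady force, possibly zero. The inputs are the force $f$ and the electromotive field $E$. Both are supported in a fixed compact subset of a relatively open set $O\subset\overline\Omega$.

The *Euler case* is $b\equiv E\equiv0$. All statements and proofs below cover it, upon deleting every magnetic component.

### B. Equilibria of the system

Let $(U,B)$ be a steady solution with $f=E=0$, smooth on $\overline\Omega$. Its characteristic velocities are
$$Z^\pm=U\pm B.$$
They are divergence-free and tangent to $\partial\Omega$, so they generate volume-preserving flows on $\overline\Omega$. A *streamline* is a complete trajectory of $U$ in $\overline\Omega$, stagnation points included.

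The space $\mathcal H=\{v\in X^0:\operatorname{curl}v=0\}$ is finite-dimensional and consists of smooth fields. Let $\Pi$ be the $L^2$ projection onto it. The field $u\times b+E$ is normal to the wall, so the magnetic fluxes $\Pi b$ are conserved for all inputs. We therefore call an initial state *admissible* if $\Pi(b_0-B)=0$.

### C. Transport properties of the equilibria

**Assumption 1.** There is $\psi\in C^\infty(\overline\Omega)$ such that $Z^+\cdot\nabla\psi<0$ and $Z^-\cdot\nabla\psi<0$ on $\overline\Omega\setminus O$.

After multiplying $\psi$ by a constant, we can choose a smooth $\sigma\ge0$, with compact support in $O$, such that
$$Z^\pm\cdot\nabla\psi\le-1+\sigma\quad\text{on }\overline\Omega.\tag{4}$$

**Lemma 1.** *Let $B=cU$, with $c$ smooth and $|c|<1$ on $\overline\Omega$. Then Assumption 1 holds if and only if every streamline meets $O$.*

*Proof.* Since $Z^\pm=(1\pm c)U$, it suffices to consider $U$. Under Assumption 1, $\psi$ would tend to $-\infty$ along a streamline avoiding $O$, which is impossible.

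Conversely, let $\Phi_t$ be the flow of $U$. By compactness there are $T>0$ and a smooth $\sigma_0\ge0$, compactly supported in $O$, with $\int_0^T\sigma_0(\Phi_tx)\,dt\ge T$ for all $x$. The function
$$\psi(x)=-\int_0^T\Big(1-\frac tT\Big)\sigma_0(\Phi_tx)\,dt$$
satisfies $U\cdot\nabla\psi=\sigma_0-\frac1T\int_0^T\sigma_0\circ\Phi_t\,dt\le\sigma_0-1$. ∎

### D. Elliptic estimates

We use the following classical facts.

- **(F1)** $P$ is bounded on $H^s$. If $s\ge1$, $v\in H^s$, and $v\cdot n=0$, then $\|v\|_s\le C(\|\operatorname{curl}v\|_{s-1}+\|\operatorname{div}v\|_{s-1}+\|v\|_0)$ [22].
- **(F2)** If $m\ge3$ and $v,w\in X^m$, then $\|Q(w\cdot\nabla v)\|_m\le C\|w\|_m\|v\|_m$ [22], [23].
- **(F3)** There is a linear operator $\mathcal A$ with $\operatorname{curl}\mathcal Av=v-\Pi v$ and $n\times\mathcal Av=0$. For all $s\ge0$ it is bounded from $X^s$ to $H^{s+1}$, and its $L^2$ adjoint $\mathcal A^\dagger$ is bounded from $H^s$ to $X^{s+1}$. These are the normal and tangential vector potentials of the Hodge decomposition [24], [25].

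## III. Control Design for the Linearized System

### A. Characteristic form of the system

Define the errors $\tilde u=u-U$ and $\tilde b=b-B$. We write $z=(\tilde u,\tilde b)$, with characteristic components $z^\pm=\tilde u\pm\tilde b$.

For $v,w\in X^m$, $m\ge3$, the field $w\cdot\nabla v-v\cdot\nabla w=\operatorname{curl}(v\times w)$ belongs to $X^0$, because $v\times w$ is normal to the wall. Hence (1)–(3) is equivalent to
$$z^\pm_t+P\big[Z^\mp\cdot\nabla z^\pm+z^\mp\cdot\nabla Z^\pm+z^\mp\cdot\nabla z^\pm\big]=Pf\pm\operatorname{curl}E.\tag{5}$$
The linearized operator is
$$(\mathcal L_0z)^\pm=-P\big[Z^\mp\cdot\nabla z^\pm+z^\mp\cdot\nabla Z^\pm\big].$$

### B. Control law

We call $(U,B)$ *exponentially stabilizable from $O$* if there are a compact set $O_0\subset O$, an integer $m\ge3$, and $C,\delta,\mu>0$ with the following property. For every admissible $z_0$ with $\|z_0\|_m\le\delta$, some inputs supported in $O_0$ produce a solution $z\in C([0,\infty);\mathcal X^m)$ of (5) with
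$$\|z(t)\|_m\le Ce^{-\mu t}\|z_0\|_m .\tag{6}$$
Open-loop inputs are allowed in this definition. The next proposition, proved in Appendix A, shows where actuation is indispensable.

**Proposition 1.** *If some trajectory of $Z^+$ or of $Z^-$ avoids $O$, then $(U,B)$ is not exponentially stabilizable from $O$. In particular, no equilibrium satisfies (6) without control.*

From now on Assumption 1 holds, and we fix $m\ge3$ and a desired rate $\mu>0$. The first part of the feedback is the damping $f=-\tau\sigma\tilde u$, $E=-\tau\sigma\mathcal A\tilde b$, with gain $\tau>0$. It leads to the operator
$$\mathcal Lz=\mathcal L_0z-\tau\big(P(\sigma\tilde u),\ \operatorname{curl}(\sigma\mathcal A\tilde b)+\Pi\tilde b\big).\tag{7}$$
The term $\Pi\tilde b$ vanishes along admissible solutions. We include it in order to work on the whole of $\mathcal X^s$.

Let $S(t)$ be the group generated by $\mathcal L$, and let $\mathcal L^\dagger$ be the formal $L^2$ adjoint of $\mathcal L$. The following result is proved in Appendix B.

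**Proposition 2.** *For every sufficiently large $\tau$ there are linearly independent $w_1,\dots,w_N\in\mathcal X^3$ (possibly $N=0$) and a real matrix $\Lambda$ with $\mathcal L^\dagger w_i=\sum_j\Lambda_{ij}w_j$, such that the following hold.*

*(a) There is a bounded projection $\mathcal P$ on $\mathcal X^1$, commuting with $S(t)$, whose kernel is $\{z:\langle z,w_i\rangle=0\text{ for all }i\}$. For some $\mu_1>\mu+1$,*
$$\|S(t)(I-\mathcal P)z\|_1\le Ce^{-\mu_1t}\|z\|_1,\qquad t\ge0.$$

*(b) There are finitely many $f_j,E_j\in C_c^\infty(O\cap\Omega)$ such that, with $c_j=(Pf_j,\operatorname{curl}E_j)$ and $G_{ij}=\langle c_j,w_i\rangle$, the pair $(\Lambda,G)$ is controllable.*

Let $\xi_i=\langle z,w_i\rangle$. Choose a real matrix $K$ such that all eigenvalues of $\Lambda+GK$ have real part less than $-\mu-1$. The control law is
$$f=-\tau\sigma\tilde u+\sum_j(K\xi)_jf_j,\qquad E=-\tau\sigma\mathcal A\tilde b+\sum_j(K\xi)_jE_j.\tag{8}$$
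With $\eta=(I-\mathcal P)z$, the linearized closed loop is the cascade
$$\dot\xi=(\Lambda+GK)\xi,\tag{9}$$
$$\eta_t=\mathcal L\eta+\sum_j(K\xi)_j(I-\mathcal P)c_j.\tag{10}$$
Subsystem (9) plays the role of the autonomous speed equation in [19], and (10) that of the transported variable.

## IV. Stability and Stabilizability Analyses

### A. Stability in $H^m$ norm

Our main result concerns the nonlinear system. Its proof is in Appendix C.

**Theorem 1.** *Let Assumption 1 hold, let $m\ge3$ and $\mu>0$, and let $\tau$ be sufficiently large. There are $\delta,C>0$ such that, for every admissible $z_0\in\mathcal X^m$ with $\|z_0\|_m\le\delta$, system (1)–(3) under (8) has a unique solution*
$$z\in C([0,\infty);\mathcal X^m)\cap C^1([0,\infty);\mathcal X^{m-1}).$$
*For all $t\ge0$ it satisfies*
$$\|z(t)\|_m+\|f(t)\|_m+\|E(t)\|_{m+1}\le Ce^{-\mu t}\|z_0\|_m.\tag{11}$$

### B. Characterization of stabilizable flows

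**Theorem 2.** *Consider any smooth steady Euler flow $U$, or any smooth steady MHD flow with $B=cU$, where $c$ is smooth and $|c|<1$. The following are equivalent.*

1. *Every streamline meets $O$.*
2. *The flow is exponentially stabilizable from $O$.*
3. *For every $m\ge3$ and $\mu>0$, a bounded linear static feedback, supported in a compact subset of $O$, achieves (11) for all small admissible data.*

*Proof.* Lemma 1 and Theorem 1 show that 1 implies 3, and 3 clearly implies 2. The trajectories of $Z^\pm=(1\pm c)U$ are the streamlines, so 2 implies 1 by Proposition 1. ∎

This is consistent with the exact controllability in [13], which requires no condition on streamlines. There, even a small perturbation is removed by a large excursion, which (6) forbids.

## V. Example

Let $\Omega$ be a smooth solid torus of revolution, with cylindrical coordinates $(r,\vartheta,x_3)$. For smooth profiles with $|\varpi_b|<\varpi$, the fields
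$$U=r\varpi(r)e_\vartheta,\qquad B=r\varpi_b(r)e_\vartheta$$
form an equilibrium with $h=0$ and $p'(r)=r(\varpi^2-\varpi_b^2)$. When $B=0$ and $(r^4\varpi^2)'<0$ somewhere, the flow violates Rayleigh's criterion and is unstable at arbitrarily short wavelengths.

The streamlines are the circles around the axis. By Theorem 2, an arbitrarily thin wedge $O=\{|\vartheta|<\vartheta_0\}$ suffices for stabilization at any rate. One may take $\psi=\psi(\vartheta)$ with $\psi'=\sigma_0-1$, where $\sigma_0\ge0$ is supported in the wedge and has mean one. In contrast, actuators that cover everything except a thin tube around one circle cannot stabilize the flow exponentially.

## VI. Conclusions and Future Work

For steady Euler flows and for field-aligned, super-Alfvénic MHD flows, we obtained a necessary and sufficient condition for exponential stabilization by localized actuation, together with a linear feedback of arbitrary decay rate.

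The results are local, and the modal gain requires solving an eigenvalue problem. For general MHD equilibria a gap remains between Assumption 1 and the necessary condition of Proposition 1. In particular, we do not treat magnetostatic equilibria, whose two families propagate in opposite directions and admit no common weight. Closing this gap is a natural next step.

## Appendix A: Proof of Proposition 1

By the symmetry $b\mapsto-b$, we may assume that a trajectory of $Z^-$ avoids $O$. Suppose that (6) holds, and fix $T>0$. Let $\Phi_t$ be the flow of $Z^-$, and set $D_t=\partial_t+Z^-\cdot\nabla$ and $M=(\nabla Z^-)^T$.

By continuity there is an interior point $x_0$ whose trajectory avoids $O_0$ on $[0,T]$. Moving $x_0$ slightly, we may assume that either $B\equiv0$ near $x_0$ (Case 1) or $B(x_0)\ne0$ (Case 2).

For a unit vector $k_0$, set $\Sigma(t,x)=k_0\cdot\Phi_{-t}(x)$ and $k=\nabla\Sigma\ne0$. Then $D_t\Sigma=0$ and $D_tk=-Mk$. Since $\det D\Phi_T=1$, we can choose $k_0$ with $|k(T,\Phi_Tx_0)|\ge1$.

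The steady form of (2) says that $Z^-$ and $B$ commute. Hence $B$ is invariant under $\Phi_t$, and $D_t(B\cdot k)=0$.

For a compactly supported amplitude $a\perp k$ and a large number $q$, define the divergence-free field
$$W[a]=\frac1{iq}\operatorname{curl}\Big(e^{iq\Sigma}\,\frac{a\times k}{|k|^2}\Big)=e^{iq\Sigma}\big(a+O(q^{-1})\big).$$
In both cases we take $a(0,x)=\kappa(x)a_0$. Here $a_0\perp k_0$ is a unit vector, and $\kappa$ is a smooth real function with $\|\kappa\|_0=1$, supported in a small ball around $x_0$.

*Case 1.* Here $B\equiv0$ near the trajectory. Solve
$$D_ta=Ma+\beta k,\qquad \beta=\frac{a\cdot Mk-k\cdot Ma}{|k|^2},$$
which preserves $a\cdot k=0$. Set $\varphi^+=\varphi^-=W[a]$.

For two solutions $a_1,a_2\perp k$, let $J=\det(a_1,a_2,k)$. Since $\operatorname{tr}M=0$, we have $D_tJ=-2J\,(k\cdot Mk)/|k|^2$, so $J/|k|^2$ is constant along trajectories. Thus the map $a(0)\mapsto a(T)$ multiplies areas by $|k(T)|$. We choose $a_0$ so that, along the trajectory of $x_0$, it is amplified by at most $|k(T)|^{1/2}$.

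*Case 2.* Perturb $k_0$ so that $B(x_0)\cdot k_0\neq0$ and $|k(T,\Phi_Tx_0)|\ge\frac12$. Solve
$$D_ta=\frac{a\cdot Mk}{|k|^2}\,k,$$
which preserves $a\cdot k=0$ and $|a|$. Define $a'$ by requiring $2(B\cdot k)a'$ to be the component of $(\nabla Z^+)^Ta$ orthogonal to $k$. Set $\varphi^+=W[a]$ and $\varphi^-=(iq)^{-1}W[a']$.

In both cases, if the support of $\kappa$ is small enough, then $\varphi^\pm$ are supported away from $O_0\cup\partial\Omega$ on $[0,T]$, and
$$\big\||k|^{-m}a(T)\big\|_0\le2^{m+1}.\tag{A.1}$$
Using $\Sigma_t+Z^+\cdot\nabla\Sigma=2B\cdot k$, we find for some scalar functions $\beta^\pm$
$$\varphi^\pm_t+Z^\mp\cdot\nabla\varphi^\pm-(\nabla Z^\mp)^T\varphi^\mp=e^{iq\Sigma}\big(\beta^\pm k+O(q^{-1})\big)=\nabla\frac{e^{iq\Sigma}\beta^\pm}{iq}+\frac{e^{iq\Sigma}}{q}r^\pm.$$
The amplitudes $r^\pm$ are compactly supported and bounded with all derivatives, uniformly in $q\ge1$. Testing (5) against $\varphi^\pm$ eliminates the inputs and the gradients:
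$$\frac d{dt}\sum_\pm\langle z^\pm,\varphi^\pm\rangle=\frac1q\sum_\pm\langle z^\pm,e^{iq\Sigma}r^\pm\rangle+\sum_\pm\langle z^\pm,z^\mp\cdot\nabla\varphi^\pm\rangle.\tag{A.2}$$

For a smooth, compactly supported amplitude $r$ and $v\in H^m$,
$$|\langle v,e^{iq\Sigma}r\rangle|\le q^{-m}\|v\|_m\Big(C_m\big\||k|^{-m}r\big\|_0+O(q^{-1})\Big),\tag{A.3}$$
where $C_m$ depends only on $m$. To see this, integrate by parts $m$ times using $e^{iq\Sigma}=(iq|k|^2)^{-1}k\cdot\nabla e^{iq\Sigma}$. Then integrate once more in every term that carries fewer than $m$ derivatives of $v$.

Take $z_0^\pm=\epsilon\operatorname{Re}\varphi^\pm(0)$. These data are admissible, being curls of compactly supported fields. As $q\to\infty$,
$$\|z_0\|_m\le\epsilon q^m\big(C_m+o(1)\big),\qquad \operatorname{Re}\sum_\pm\langle z_0^\pm,\varphi^\pm(0)\rangle\ge\epsilon\big(\tfrac12+o(1)\big).$$
Integrate (A.2) over $[0,T]$ and use (6), (A.1), and (A.3). Divide by $\epsilon$ and let $\epsilon\to0$, which removes the quadratic term. Then let $q\to\infty$. We obtain $\frac12\le C'_mCe^{-\mu T}$, with $C_m'$ independent of $T$. This is false for large $T$. ∎

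## Appendix B: Proof of Proposition 2

### Step 1: The groups

Push-forward by the flow of $Z^\pm$ is a $C_0$-group on every $X^s$. Its generator acts on $X^{s+1}$ as $v\mapsto v\cdot\nabla Z^\pm-Z^\pm\cdot\nabla v$. Moreover,
$$P(Z^\pm\cdot\nabla v)=Z^\pm\cdot\nabla v-v\cdot\nabla Z^\pm+P(v\cdot\nabla Z^\pm),$$
and
$$(\mathcal L_0^\dagger z)^\pm=P\big[Z^\mp\cdot\nabla z^\pm-(\nabla Z^\mp)^Tz^\mp\big].$$
The magnetic damping in (7) equals $P(\sigma\tilde b)+R_0\tilde b$, where
$$R_0v=P(\nabla\sigma\times\mathcal Av-\sigma\Pi v)+\Pi v.$$
By (F3), both $R_0$ and $R_0^\dagger$ map $X^{s}$ boundedly into $X^{s+1}$.

Thus $\mathcal L$ and $\mathcal L^\dagger$ are bounded perturbations of push-forward generators. They generate $C_0$-groups $S(t)$ and $S^\dagger(t)$ on every $\mathcal X^s$, consistently in $s$. These groups are adjoint in $\mathcal X^0$, as one checks on smooth data.

### Step 2: The weighted estimate

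Set $\nu=\mu+2$. Both groups, and also the nonlinear closed loop, obey equations of the form
$$z^\pm_t+P\big[(\varepsilon Z^\mp+\theta z^\mp)\cdot\nabla z^\pm+\tau\sigma z^\pm+(\mathcal Mz)^\pm\big]=(Rz)^\pm.\tag{B.1}$$
Either $\varepsilon=1$ and $(\mathcal Mz)^\pm=z^\mp\cdot\nabla Z^\pm$, or $\varepsilon=-1$ and $(\mathcal Mz)^\pm=(\nabla Z^\mp)^Tz^\mp$. The operator $R$ is bounded from $\mathcal X^{s-1}$ to $\mathcal X^s$. We allow $\theta=0$ with $1\le s\le m$, or $\theta=1$ with $s=m$. Define
$$\rho=e^{\varepsilon\tau\psi},\qquad I_s=\sum_\pm\sum_{|\gamma|=s-1}\|\rho\,\partial^\gamma\operatorname{curl}z^\pm\|_0^2 .$$

**Lemma 2.** *There is $\tau_0>\nu$, independent of $R$, such that for $\tau\ge\tau_0$ every solution $z\in C([0,T];\mathcal X^s)$ of (B.1) satisfies*
$$\dot I_s\le-2\nu I_s+C\|z\|_0^2+C\theta\|z\|_s^3.\tag{B.2}$$
*Moreover, $I_s+\|z\|_0^2$ is equivalent to $\|z\|_s^2$.*

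*Proof.* The constants $C_1,C_2,C_3$ below do not depend on $\tau$ or $R$, while $C$ may.

Apply (F1) to the tangent fields $\rho z^\pm$. Every term in which a derivative falls on $\rho$ contains at most $s-1$ derivatives of $z$. Hence
$$\|\rho\nabla^sz\|_0\le C_1I_s^{1/2}+C\|z\|_{s-1}.\tag{B.3}$$
The equivalence of norms follows by interpolation.

Let $g=\partial^\gamma\operatorname{curl}z^\pm$ with $|\gamma|=s-1$. Since $\operatorname{curl}P=\operatorname{curl}$, equation (B.1) gives
$$g_t+(\varepsilon Z^\mp+\theta z^\mp)\cdot\nabla g+\tau\sigma g=F,$$
$$\|\rho F\|_0\le C_2\|\rho\nabla^sz\|_0+C\|z\|_{s-1}+C\theta\|z\|_s^2.$$
Indeed, the linear terms of order $s$ in $F$ have coefficients given by $\nabla Z^\pm$. The commutator with $\tau\sigma$ and the contribution of $R$ are of order $s-1$. The quadratic terms are products $\nabla^jz\,\nabla^{m+1-j}z$ with $1\le j\le m$, which are bounded in $L^2$ by $C\|z\|_m^2$ because $m\ge3$.

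The advecting field is Lipschitz, divergence-free, and tangent to the wall. Integration along its flow therefore justifies, for $g\in C([0,T];L^2)$, the identity
$$\frac12\frac d{dt}\|\rho g\|_0^2=\tau\int_\Omega\big(Z^\mp\cdot\nabla\psi-\sigma+\varepsilon\theta\,z^\mp\cdot\nabla\psi\big)\rho^2|g|^2+\langle\rho g,\rho F\rangle .$$
Summing, and using (4) and (B.3), we get
$$\dot I_s\le-2(\tau-C_3)I_s+C\|z\|_s\|z\|_{s-1}+C\theta\|z\|_s^3.$$
By interpolation, the middle term is at most $2I_s+C\|z\|_0^2$. Take $\tau_0=\nu+C_3+1$, with $C_3$ maximized over $s$ and $\varepsilon$. ∎

### Step 3: Modal decomposition

Fix $\tau\ge\tau_0$. Lemma 2 and the boundedness of $S(t)$ on $\mathcal X^0$ give, for $1\le s\le m$,
$$\|S(t)z\|_s\le Ce^{-\nu t}\|z\|_s+C_t\|z\|_0,\tag{B.4}$$
with $C$ independent of $t\geq0$. The same holds for $S^\dagger(t)$.

The embedding $\mathcal X^s\subset\mathcal X^0$ is compact. So, for any $\epsilon>0$, we have $\|z\|_0\le\epsilon\|z\|_s$ on a closed subspace of finite codimension. By (B.4), $S(t)$ is then within $Ce^{-\nu t}+C_t\epsilon$ of a finite-rank operator. Consequently, $S(1)$ and $S^\dagger(1)$ have essential spectral radius at most $e^{-\nu}$ on $\mathcal X^s$.

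Let $\mathcal X^{-1}$ be the dual of $\mathcal X^1$. The space $\mathcal X^3$ embeds densely in it. The dual operator $S(1)'$ extends $S^\dagger(1)$, and it also has essential spectral radius at most $e^{-\nu}$.

We compare the two spectral decompositions by a standard argument (cf. [26, App. A]). After complexification, the resolvents of $S^\dagger(1)$ on $\mathcal X^3$ and of $S(1)'$ on $\mathcal X^{-1}$ are meromorphic outside the disc of radius $e^{-\nu}$. They agree on $\mathcal X^3$ near infinity, hence throughout this region.

Choose $\mu_1\in(\mu+1,\nu)$ so that the circle of radius $e^{-\mu_1}$ avoids both spectra. The two Riesz projections for the exterior of this circle are real, have finite rank, and agree on $\mathcal X^3$. By density they have the same range $\mathcal V\subset\mathcal X^3$.

Let $\mathcal P$ be the corresponding Riesz projection of $S(1)$ on $\mathcal X^1$. It commutes with $S(t)$, and its kernel is the annihilator of $\mathcal V$. On this kernel $S(1)$ has spectral radius less than $e^{-\mu_1}$. This proves (a), with $w_1,\dots,w_N$ a real basis of $\mathcal V$.

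The finite-dimensional space $\mathcal V$ is invariant under $S^\dagger(t)$, hence under $\mathcal L^\dagger$. This defines $\Lambda$. Its eigenvalues satisfy $\operatorname{Re}\lambda>-\mu_1>-\tau$.

### Step 4: Unique continuation

**Lemma 3.** *Let $w=(\varphi,\chi)\in\mathcal X^3$ be complex-valued and satisfy $\mathcal L^\dagger w=\lambda w$ with $\lambda\ne-\tau$. If $\varphi=0$ and $\operatorname{curl}\chi=0$ in $O\cap\Omega$, then $w=0$.*

*Proof.* Set $\omega=\operatorname{curl}\varphi$ and $\zeta=\operatorname{curl}\chi$. By hypothesis, $\langle\sigma\tilde u,\varphi\rangle=0$ and $\langle\sigma\mathcal A\tilde b,\zeta\rangle=0$ for all $(\tilde u,\tilde b)$. The magnetic component of $\mathcal L_0z$ is $\operatorname{curl}(U\times\tilde b+\tilde u\times B)$. Integration by parts therefore gives
$$\lambda\varphi=P\big[U\cdot\nabla\varphi-(\nabla U)^T\varphi+B\times\zeta\big],$$
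$$\lambda\chi=P\big[-B\cdot\nabla\varphi+(\nabla B)^T\varphi+\zeta\times U\big]-\tau\Pi\chi.\tag{B.5}$$
Taking curls, then adding and subtracting, we obtain
$$Z^\mp\cdot\nabla(\omega\pm\zeta)=\ell^\pm(\varphi,\nabla\varphi,\zeta),$$
where $\ell^\pm$ are linear expressions with smooth coefficients.

Let $g$ collect $\omega\pm\zeta$ and their first derivatives, so that $g\in H^1$. For each component $g_i$, and the appropriate $Z\in\{Z^+,Z^-\}$,
$$|Z\cdot\nabla g_i|\le C\Big(|g|+\sum_{j\le2}|\nabla^j\varphi|\Big),\qquad|\Delta\varphi|=|\operatorname{curl}\omega|\le C|g|.\tag{B.6}$$

Let $\Gamma$ be the support of $(\varphi,\zeta)$ in $\Omega$. It is disjoint from $O$. Suppose that $\Gamma\neq\emptyset$.

Take $d\in C^\infty(\overline\Omega)$, positive in $\Omega$, with $d=0$ and $\nabla d\ne0$ on $\partial\Omega$. Since $Z^\pm$ are tangent to the wall, $|Z^\pm\cdot\nabla d|\le Cd$. For small $\epsilon>0$, the function $\psi_1=\psi-\epsilon\log d$ thus satisfies $Z^\pm\cdot\nabla\psi_1\le-\frac12$ on $\Gamma$. It tends to $+\infty$ at the wall, so it attains its minimum over $\Gamma$ at some $x_0\in\Omega$. Put
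$$\psi_2(x)=\psi_1(x_0)-\psi_1(x)-|x-x_0|^2,\qquad\Theta=e^{L\psi_2}.$$
Then $\psi_2\le-|x-x_0|^2$ on $\Gamma$. Also, $Z^\pm\cdot\nabla\psi_2>0$ on a small closed ball $\overline{\mathcal B}\subset\Omega$ centered at $x_0$.

Write $\|v\|_*=\|e^{q\Theta}v\|_0$. Since $\nabla\psi_2\ne0$ on $\overline{\mathcal B}$, the classical Carleman estimate [27, Sec. 3] states the following. For $L$ large and fixed, all large $q$, and all $v\in H^2$ compactly supported in $\mathcal B$,
$$q^3\|v\|_*^2+q\|\nabla v\|_*^2\le C\|\Delta v\|_*^2.$$
Together with $\|\nabla^2(e^{q\Theta}v)\|_0=\|\Delta(e^{q\Theta}v)\|_0$, this gives
$$\sum_{j\le2}\|\nabla^jv\|_*\le Cq^{1/2}\|\Delta v\|_*.\tag{B.7}$$
For $v\in H^1$ compactly supported in $\mathcal B$, we also have
$$-\operatorname{Re}\int e^{2q\Theta}\,\bar v\,Z^\pm\cdot\nabla v=q\int(Z^\pm\cdot\nabla\Theta)\,e^{2q\Theta}|v|^2,$$
and therefore
$$q\|v\|_*\le C\|Z^\pm\cdot\nabla v\|_*.\tag{B.8}$$

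Let $\kappa\in C_c^\infty(\mathcal B)$ equal one near $x_0$. On $\Gamma\cap\operatorname{supp}\nabla\kappa$ we have $\Theta\le1-2\alpha$ for some $\alpha>0$, and all commutators with $\kappa$ are supported in this set. Hence (B.6)–(B.8) yield
$$\sum_{j\le2}\|\nabla^j(\kappa\varphi)\|_*\le Cq^{1/2}\big(\|\kappa g\|_*+e^{q(1-2\alpha)}\big),$$
$$q\|\kappa g\|_*\le C\Big(\|\kappa g\|_*+\sum_{j\le2}\|\nabla^j(\kappa\varphi)\|_*+e^{q(1-2\alpha)}\Big).$$
For large $q$, it follows that
$$\|\kappa g\|_*+\|\kappa\varphi\|_*\le Cq^{1/2}e^{q(1-2\alpha)}.$$
Since $\Theta>1-\alpha$ near $x_0$, letting $q\to\infty$ shows that $g$ and $\varphi$ vanish near $x_0$. This contradicts $x_0\in\Gamma$.

Thus $\varphi=\zeta=0$ in $\Omega$, and so $\chi\in\mathcal H$. Now (B.5) gives $(\lambda+\tau)\chi=0$. ∎

### Step 5: Controllability

Consider the linear map
$$(f,E)\mapsto\big(\langle(Pf,\operatorname{curl}E),w_i\rangle\big)_{i\le N},\qquad f,E\in C_c^\infty(O\cap\Omega).$$
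Choose finitely many $(f_j,E_j)$ whose images span its range.

Suppose that $y\in\mathbb C^N$ satisfies $y^T\Lambda=\lambda y^T$ and $y^TG=0$. Then $w=\sum_iy_iw_i=(\varphi,\chi)$ satisfies $\mathcal L^\dagger w=\lambda w$. Moreover, $\langle f,\varphi\rangle+\langle E,\operatorname{curl}\chi\rangle=0$ for all such $f,E$. Lemma 3 gives $w=0$, hence $y=0$. The Hautus test now proves (b). ∎

## Appendix C: Proof of Theorem 1

Let $\mathcal L_cz=\mathcal Lz+\sum_j(K\xi)_jc_j$, and consider
$$z_t=\mathcal L_cz+\mathcal N(z),\qquad\mathcal N(z)^\pm=-P(z^\mp\cdot\nabla z^\pm).\tag{C.1}$$
Along (C.1) we have $\frac d{dt}\Pi\tilde b=-\tau\Pi\tilde b$, while (2) conserves $\Pi\tilde b$. For admissible data, (C.1) is therefore equivalent to the closed loop (1)–(3), (8).

*Local existence.* Equation (C.1) has the form
$$z^\pm_t+P\big((Z^\mp+z^\mp)\cdot\nabla z^\pm\big)=(\mathcal Kz)^\pm,$$
with $\mathcal K$ linear and bounded on both $\mathcal X^0$ and $\mathcal X^m$. The classical iteration for the Euler equations applies, as follows.

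Given $w,F\in C([0,T];X^m)$, consider
$$v_t+w\cdot\nabla v=Q(w\cdot\nabla Pv)+F,\qquad v(0)\in X^m.$$
By (F2), this is a bounded perturbation of a transport equation in $H^m$, so it is uniquely solvable. Its solution stays in $X^m$, because $(Qv)_t=-Q(w\cdot\nabla Qv)$ conserves $\|Qv\|_0$.

Iterate with $w=Z^\mp+z^\mp$ and $F=(\mathcal Kz)^\pm$ taken from the previous step. The iterates are bounded in $H^m$ and contract in $L^2$, on a time interval that depends only on $\|z_0\|_m$. The limit solves transport equations whose coefficients and sources are bounded in $H^m$, so it is continuous in $H^m$. Uniqueness follows from the $L^2$ estimate for differences. The solution continues as long as $\|z\|_m$ stays bounded.

*Decay of the cascade.* By (9), solutions of $z_t=\mathcal L_cz$ satisfy
$$\|\mathcal Pz(t)\|_1\le C|\xi(t)|\le Ce^{-(\mu+1)t}\|z_0\|_1.$$
Duhamel's formula in (10) and Proposition 2(a) give the same bound for $\|\eta(t)\|_1$. Thus
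$$\|e^{t\mathcal L_c}z_0\|_1\le Ce^{-(\mu+1)t}\|z_0\|_1.\tag{C.2}$$

*Nonlinear estimate.* On the interval of existence of (C.1), define
$$Y(t)=\sup_{0\le t'\le t}e^{\mu t'}\|z(t')\|_m.$$
Since $\|\mathcal N(z)\|_1\le C\|z\|_m^2$, Duhamel's formula and (C.2) give
$$\|z(t)\|_1\le Ce^{-\mu t}\big(\|z_0\|_m+Y(t)^2\big).\tag{C.3}$$

The modal part of the feedback is bounded from $\mathcal X^0$ to $\mathcal X^m$, so it can be included in $R$. Hence (C.1) has the form (B.1) with $\varepsilon=\theta=1$ and $s=m$. Lemma 2 applies with the same gain $\tau$, because $\tau_0$ does not depend on $R$.

Integrating (B.2), and using (C.3) and $\nu>\mu$, we obtain
$$I_m(t)\le Ce^{-2\mu t}\big(\|z_0\|_m^2+Y(t)^3+Y(t)^4\big).$$
Together with (C.3) and the equivalence of norms in Lemma 2, this yields
$$Y(t)^2\le C\big(\|z_0\|_m^2+Y(t)^3+Y(t)^4\big),$$
with $C$ independent of $t$.

The function $Y$ is continuous and $Y(0)=\|z_0\|_m$. For $\delta$ small, it follows that $Y(t)\le C\|z_0\|_m$ on the whole interval of existence. The solution is therefore global. The bounds on $f$ and $E$ in (11) follow from (8) and (F3). ∎
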